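\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\re}{Re}
\newcommand{\Loc}{\mathrm{Loc}}
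\newcommand{\QCoh}{\mathrm{QCoh}}
\newcommand{\Mod}{\mathrm{Mod}}

\begin{document}

\title{Hecke eigensheaves from Hitchin fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be any semisimple group of adjoint type. We quantize every smooth Hitchin fiber to a sheaf on the whole stack of $G$-bundles, with coefficients in the Novikov ring of the fiber, and prove that the specializations of this sheaf are Hecke eigensheaves. Their eigenvalues quantize the spectral curve, and include the very general local system. This carries out a program of Shende, with Tamarkin's category in place of the Fukaya category and with no restriction on degree or stability. The proof uses neither vertex algebras nor the geometric Langlands equivalence.
\end{abstract}

\maketitle

\section{Introduction}

Fix a compact Riemann surface $C$ of genus $g\ge 2$ and a complex semisimple group $G$ of adjoint type, and put $X=\mathrm{Bun}_G(C)$. The Hecke correspondences preserve the fibers of the Hitchin map $h:T^*X\to B$, and it is an old idea that Hecke eigensheaves should be quantizations of these fibers \cite{BD,KW}.

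Shende \cite{Sh} proposed to realize this idea by symplectic topology. Using Floer theory, he attached to a smooth Hitchin fiber a microsheaf on the moduli space of stable Higgs bundles, provided that the relevant component is a manifold and is proper over $B$. He left open whether eigensheaves can be obtained in this way. One obstacle is that Hecke operators preserve neither stability nor degree. Kuwagaki, Petr and Shende refined the construction for rational fibers, and suggested that the question should be approached through sheaves with non-conic microsupport \cite[Rem.~1.8]{KPS}.

\vspace{2mm}

In this article we quantize Hitchin fibers by such sheaves, directly on the stack $X$, and prove the Hecke property.

We take coefficients in $k=\overline{\Q}$. Tamarkin's category $\cT(X)$ consists of certain sheaves on $X\times\R$. An object $F$ has a closed microsupport $|F|\subset T^*X$, which need not be conic. Translation along $\R$ gives functors $T_c$ and maps $F\to T_cF$ for $c\ge0$. The filtered complex
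$$\Hom^\infty(F,F')=\varinjlim_c\Hom(F,T_cF')$$
plays the role of the Floer complex over the Novikov field. Pushing forward along $\pi:X\times\R\to X$ returns an ordinary sheaf.

Let $B^\circ\subset B$ be the locus where the cameral cover is smooth; by a smooth fiber we mean a fiber over $B^\circ$. Let $b\in B^\circ$, and let $L$ be the part of $h^{-1}(b)$ over a connected component $X_d$ of $X$. It is a compact torus. Write $\theta$ for the real Liouville form, $\Gamma=H_1(L,\Z)$, and $a_\gamma(b)=\int_\gamma\theta$. The \emph{Novikov ring of $L$} is
$$\Lambda_L=\Big\{\sum_{\gamma\in\Gamma}c_\gamma z^\gamma \ \Big|\ c_\gamma\in k,\ \ \#\{\gamma: c_\gamma\ne0,\ a_\gamma(b)\le c\}<\infty\text{ for all }c\Big\}.$$
It is a domain, with valuation $\val_b=\min\{a_\gamma(b):c_\gamma\neq0\}$. Let $\cN=h^{-1}(0)$ be the nilpotent cone, and let $r$ be the degree of $h$ on a general cotangent fiber.

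\begin{theorem}\label{thm:quant}
There is an object $\cW_L\in\cT(X)$ microsupported in $L$, canonical up to translation, with the following properties.
\begin{enumerate}
\item Its translates generate the category of objects microsupported in $L$, and there is an isomorphism of filtered algebras $\Hom^\infty(\cW_L,\cW_L)\cong\Lambda_L$.
\item The sheaf of $\Lambda_L$-modules $F_L=\pi_*\cW_L$ is microsupported in $\cN$. On the very stable locus of $X_d$ it is, up to shift, a local system of free modules of rank $r$.
\end{enumerate}
\end{theorem}

One should regard $F_L$ as the quantization of $L$ with its universal rank one local system. A unitary local system over the Novikov field, with holonomy $\mathrm{hol}$, corresponds to the specialization $z^\gamma\mapsto\mathrm{hol}(\gamma)T^{a_\gamma(b)}$.

Let $\cO$ be the coordinate ring of the character variety of $\pi_1(C)$ in the dual group $G^\vee$. Our main result is the following.

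\begin{theorem}\label{thm:hecke}
Let $K$ be an uncountable algebraically closed extension of $k$, and $u:\Lambda_L\to K$ any homomorphism of $k$-algebras.
\begin{enumerate}
\item The sheaf $F_L\otimes_{\Lambda_L}K$ is the restriction to $X_d$ of a Hecke eigensheaf on $X$. We denote its eigenvalue by $\sigma_u$.
\item There is an \emph{injective} homomorphism $\cO\to\Lambda_L$, independent of $u$, whose composite with $u$ is the character of $\sigma_u$.
\item Suppose $K$ has a real valuation and $\val\circ u\ge\val_b$. Let $\rho$ be an irreducible representation of $G^\vee$ with trivial central character. Then $\rho(\sigma_u)$ has a harmonic norm (Definition \ref{def:norm}) whose slopes are real parts of branches of the spectral curve of $(b,\rho)$, and all extremal branches occur. In particular the character of $\sigma_u$ determines $b$.
\end{enumerate}
\end{theorem}

Part (3) applies to all unitary local systems on $L$. Part (2) allows us to return to complex coefficients:

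\begin{corollary}\label{cor:general}
Let $\sigma$ be a complex $G^\vee$-local system whose character $\cO\to\C$ is injective; this holds for very general $\sigma$. Then $\sigma\cong\sigma_u$ for some $u:\Lambda_L\to\C$.
\end{corollary}

Here is an outline of the proof. We first quantize the Hitchin flows on the stack. This lets us cut off any sheaf to the preimage of a convex set $P\subset B^\circ$. We cut off a skyscraper and split off a summand $\cW_P$ corresponding to one local section of $h$. By Morse theory its endomorphism ring is a deformation of a completion of $k[\Gamma]$. The deformation could be noncommutative, which is how obstructedness of $L$ would appear here. We exclude this by moving $b$ around the circle $e^{is}b$. Next, the Hecke operators act on modules over this ring, which gives the map $\cO\to\Lambda_L$. The spectral curve can be recovered, up to finitely many choices, from the induced valuation on $\cO$. Since $\dim_\R B=\dim\cO$, the map is injective, and the Hecke property then follows by descent.

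\vspace{2mm}

The existence of eigensheaves is known by other means: see \cite{FGV} for $GL_n$, \cite{BD} for opers, and \cite{GLC} in general. What is new here is their construction from the symplectic geometry of Hitchin fibers. Sheaf quantization of spectral curves, and its Floer-theoretic counterpart, are studied in \cite{Ku,CN}. We borrow several ideas. Projectors were built from quantized flows by Chiu \cite{Ch}; see also \cite{KSZ}. Localizing over subsets of the base of an integrable system follows \cite{Ab,Va}. The circle argument is modeled on the rotation of complex structures of Solomon and Verbitsky \cite{SV}. Harmonic norms are an elementary form of the harmonic maps to buildings of \cite{GrS,KNPS}.

\begin{remark}
We do not prove that $F_L\otimes K$ restricts to the Floer-theoretic microsheaf of \cite{Sh}, in the cases where the latter is defined. We replace the Floer-theoretic step of \cite{Sh} and make no comparison with it.
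\end{remark}

\section{Hitchin fibers and Hecke operators}\label{sec:facts}

We first collect the facts we need about the Hitchin system. Put $\Omega=h^{-1}(B^\circ)$, $V=\Gamma\otimes\R$, and $n=\dim V=\dim_\R X=(2g-2)\dim G$.

\begin{enumerate}
\item[(F1)] $\Omega$ is a smooth variety, and $h:\Omega\to B^\circ$ is a proper Lagrangian submersion. Each fiber consists of one torus over each component of $X$, and the cameral covers $\widetilde C_b$ are connected \cite{Hi,Fa,DP}.
\item[(F2)] A dense open substack of $X$ is a smooth variety consisting of very stable bundles \cite{Fa,Gi,BH}. Over a compact subset of it, $h$ is proper. In particular $h:T_y^*X\to B$ is finite, of degree $r$, for $y$ in this substack.
\item[(F3)] The canonical bundle of $X$ has a square root \cite[Sec.~4]{BD}.
\end{enumerate}

The periods $a_\gamma$ are pluriharmonic, and form a local diffeomorphism $a$ from $B^\circ$ to $V^*$. We use $a$ as a coordinate. Convex subsets of $B^\circ$ will always lie in a small closed ball in such a chart. We call a point $y$ as in (F2) \emph{good} for $b$ if $T_y^*X$ is transverse to $h^{-1}(b)$. By generic smoothness, the good points form a dense open set.

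\begin{lemma}\label{lem:extend}
Let $X'\subset X$ be a quasi-compact open substack containing the image of $\Omega$. There is a presentation $X'=Y/J$, with $Y$ a smooth variety and $J$ a linear algebraic group, with the following property. Every compactly supported smooth function on $\Omega$, extended by zero to $T^*X'$, is induced by a $J$-invariant smooth function on $T^*Y$ with complete Hamiltonian flow.
\end{lemma}

\begin{proof}
Let $Y$ parameterize bundles in $X'$ trivialized along a large effective divisor $\Delta$. Then $T^*Y/J$ is open in the stack of $K_C(\Delta)$-twisted Higgs bundles. In the twisted Hitchin base, let $B'$ be the complement of the images of the bases of proper Levi subgroups. It is open, and contains $B^\circ$ by (F1). Every Higgs bundle over $B'$ is stable, so the part of $T^*Y/J$ over $B'$ is a separated Deligne--Mumford stack \cite{Fa,Sc}.

Thus $\Omega$ is a closed submanifold of an open manifold $\Omega'$ in this part, which we may take to meet $T^*X'$ only in $\Omega$. Extend the function to a compactly supported function on $\Omega'$. Its support is closed over $B'$, by separatedness, and has compact image in $B'$. Hence it is closed in $T^*Y/J$, and extension by zero gives a smooth invariant function on $T^*Y$. The Hamiltonian vector field is $J$-invariant and has $J$-cocompact support, so it is complete.
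\end{proof}

For a representation $\rho$ of $G^\vee$, let $H_\rho$ be the Hecke functor from sheaves on $X$ to sheaves on $X\times C$, and $H_{\rho,x}$ its restriction to $x\in C$. These functors also act with parameters, and commute with pushforward along the parameters.

The microsupport of the Hecke kernel lies in the conormals to the strata of the Hecke stack. This has the following consequence; see \cite{NY}, and also \cite{DP} and \cite[Sec.~2]{Sh}. Let $\lambda_b$ be the tautological $\mathfrak t^*$-valued one-form on $\widetilde C_b$, with a suitable sign.

\begin{enumerate}
\item[(F4)] Suppose $(\xi',\eta)\in T^*X\times T_x^*C$ lies in the microsupport of $H_\rho F$. Then $\xi'$ arises from some $\xi$ in the microsupport of $F$ by a modification at $x$ which respects the Higgs fields. Its type is a weight $\nu$ of $\rho$, and $\eta=\langle\nu,\lambda_b(\tilde x)\rangle$, where $b=h(\xi)=h(\xi')$ and $\tilde x$ lies over $x$. Covectors along the parameters are unchanged.
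\item[(F5)] Suppose $b\in B^\circ$ and $\widetilde C_b$ is unramified over $x$, and choose a local branch $\tilde x$. Then such modifications are indexed by coweights $\nu$ of $G$. They are translations $R_{\nu,x}$ of $h^{-1}(b)$, additive in $\nu$ and algebraic in $(b,\tilde x)$. As one-forms in $(\xi,x)$, we have $R_\nu^*\theta+\re\langle\nu,\lambda_b\rangle=\theta$.
\end{enumerate}

For $\nu\neq0$ the form $\langle\nu,\lambda_b\rangle$ is not identically zero. Indeed, $\widetilde C_b$ is connected, so the $\nu$ for which it vanishes span a Weyl-invariant subspace, and this subspace contains no coroot. By (F5), $R_{\nu,x}$ is therefore nonconstant in $x$.

Finally, let $\cR=\Hom(\pi_1C,G^\vee)$ and $\Loc=\cR/G^\vee$. As $G^\vee$ is simply connected and $g\geq 2$, the scheme $\cR$ is classical and integral \cite{BD,Li}. The ring $\cO=\cO(\cR)^{G^\vee}$ has dimension $n$. Over a dense open subset of $\operatorname{Spec}\cO$, the scheme $\cR$ is a torsor for the adjoint group of $G^\vee$.

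By \cite[Sec.~1]{GKRV}, an action of $\QCoh(\Loc)$ on a category is the same as a system of actions of $\mathrm{Rep}(G^\vee)^{\otimes I}$, locally constant over $C^I$ and compatible with maps of finite sets $I$. The Hecke functors give such an action on the category $sh_\cN(X)$ of sheaves microsupported in $\cN$ \cite{NY}. A \emph{Hecke eigensheaf} with eigenvalue $\sigma\in\Loc(K)$ is an object of $sh_\cN(X)\otimes_{\QCoh(\Loc)}\Mod(K)$.

\section{Hamiltonian flows and cutoffs}

Sheaves are unbounded complexes, and categories are stable $\infty$-categories. We use the microsupport estimates of \cite{KS} in this generality; see \cite{RS,JT}.

For a manifold $M$, let $(t,\tau)$ be coordinates on $T^*\R$. The category $\cT(M)$ consists of the sheaves $F$ on $M\times\R$ with $SS(F)\subset\{\tau\ge0\}$ and $\pi_!F=0$ \cite{Ta,GS}. We put
$$ss(F)=SS(F)\cap\{\tau=1\}\subset T^*M\times\R,$$
and write $|F|$ for the closure of its image in $T^*M$. If $|F|$ is empty then $F=0$. A sheaf $A$ on $M$ is regarded as the object $A\boxtimes k_{[0,\infty)}$. For stacks these notions are defined on smooth charts.

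For closed $Z\subset T^*M$, the subcategory $\cT_Z$ of objects with $|F|\subset Z$ is closed under limits and colimits. Let $O$ be the complement of $Z$, and $\cL(O)\cong\cT/\cT_Z$ the left orthogonal of $\cT_Z$. It is generated under colimits by the lens sheaves of \cite[Sec.~3]{GV}, so its objects satisfy $|F|\subset\overline O$.

\begin{lemma}\label{lem:closure}
Away from the zero section, $SS(F)$ lies in the closure of $\{(\tau\xi,t,\tau):\xi\in|F|,\ \tau>0\}$.
\end{lemma}

\begin{proof}
Let $U$ be the complement of this closure and of the zero section, so that $\tau=0$ on $SS(F)\cap U$. By \cite[Prop.~5.1.1]{KS}, it suffices to show $R\Gamma_c(F\otimes A)=0$ for compactly supported $A$ with $SS(A)\subset -U\cup0$. The estimates for tensor product and proper pushforward show that $c\mapsto R\Gamma_c(F\otimes T_cA)$ is a sheaf on $\R$ microsupported in the zero section. It is therefore constant. Its compactly supported cohomology is $R\Gamma_c(\pi_!F\otimes\pi_!A)=0$, so it vanishes.
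\end{proof}

By this lemma and the estimate for linear projections in \cite[Sec.~1]{GS}, $SS(\pi_*F)$ lies in the asymptotic cone of $|F|$. In particular, for $F\in\cT(X)$,
\begin{equation}\label{eq:nilp}
h(|F|)\text{ bounded}\quad\Longrightarrow\quad SS(\pi_*F)\subset\cN.
\end{equation}

Let $\cT^\infty$ be the category with the objects of $\cT$ and the morphisms $\Hom^\infty$. The functor $\pi_*$ inverts $F\to T_cF$, so it factors through $\cT^\infty$.

Suppose $N$ is a bounded convex open set and the $N$-momentum of $F\in\cT(M\times N)$ is bounded by $c$. By Lemma \ref{lem:closure} the restrictions $F_s$, for $s\in N$, are noncharacteristic, and $F$ is constant along $N$ if $c=0$. In general there are natural interleaving maps
$$T_{-c|s-s_0|}F_{s_0}\to F\to T_{c|s-s_0|}F_{s_0}$$
on $M\times N$ \cite[Sec.~6]{GS}. They identify $F$ with a constant family in $\cT^\infty(M\times N)$. We call this identification \emph{parallel transport}.

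\vspace{2mm}

For a function $f$ on $T^*M$, let $\phi_f^s$ be its Hamiltonian flow, lifted to $T^*M\times\R$ by $\dot t=f-\theta(\dot\xi)$. Put $\phi_f=\phi_f^1$. We need to quantize flows without compact support; the lack of a general statement of this kind is noted in \cite[Sec.~6.1]{KSZ}. Let $(s,p)$ be coordinates on the cotangent bundle of the time line.

\begin{proposition}\label{prop:complete}
Suppose the flow of $f$ is complete. Then restriction to $s=0$ is an equivalence $\cT_{\{p=-f\}}(M\times\R)\to\cT(M)$. Its inverse takes $F$ to an object whose $ss$ is
$$\{(\phi^s_f\zeta,s,-f(\zeta)):\zeta\in ss(F),\ s\in\R\}.$$
\end{proposition}

\begin{proof}
Let $\psi(\zeta,s,p)=(\phi_f^s\zeta,s,p-f(\zeta))$. The case $f=0$ was noted above. So it suffices to construct an autoequivalence $\Psi$ of $\cT(M\times\R)$ which moves $ss$ by $\psi$ and does not change the restriction to $s=0$. For compactly supported $f$, and in families of such, this is provided by \cite{GKS}.

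Exhaust $T^*M$ by relatively compact open sets $O_m'$, and put $O_m=O'_m\times T^*(-m,m)$. Choose a compactly supported $f_m$ which equals $f$ near all trajectories issuing from $\overline{O'_m}$, for times $|s|\le m$. Its quantization $\Psi_m$ restricts to an equivalence $\cL(O_m)\to\cL(\psi O_m)$.

Interpolate linearly between $f_m$ and $f_{m+1}$, and apply the resulting family of functors to an object of $\cL(O_m)$. That object is microsupported in $\overline{O_m}$, so the momentum of the family in the interpolation parameter is zero. The family is thus constant. This gives $\Psi_m\cong\Psi_{m+1}$ on $\cL(O_m)$, by an isomorphism which is the identity at $s=0$.

The inclusions of the $\cL(O_m)$ have colimit-preserving right adjoints, and their common right orthogonal is zero. Hence $\cT(M\times\R)$ is their colimit in presentable categories. By completeness the $\psi O_m$ also exhaust the cotangent bundle, so the same holds for the $\cL(\psi O_m)$. Let $\Psi$ be the colimit of the $\Psi_m$. It induces $\Psi_m$ on the quotient category $\cL(O_m)$ for every $m$, and so it moves $ss$ by $\psi$.
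\end{proof}

\begin{proposition}\label{prop:stack}
Let $f=(f_1,\dots,f_m)$ be Poisson commuting functions on $T^*X$, each the sum of a constant and a compactly supported function on $\Omega$. For any manifold $N$, restriction to $0$ is an equivalence
$$\cT_{\{p=-f\}}(X\times N\times\R^m)\to\cT(X\times N).$$
Its inverse moves $ss$ by the flows of the $f_i$.
\end{proposition}

\begin{proof}
First let $m=1$. Write $X'=Y/J$ as in Lemma \ref{lem:extend}. Let $Y_j=Y\times J^j$ be the terms of the \v Cech nerve, and $Z_j\subset T^*Y_j$ the closed set of covectors pulled back from $X$. The extension of $f$ to $T^*Y$ is complete and preserves $Z_0$, and so its pullback to $T^*Y\times T^*J^j$ is complete and preserves $Z_j$. By Proposition \ref{prop:complete}, restriction is an equivalence on $Y_j\times N$ after we impose the condition $\xi\in Z_j$ on both sides. These categories depend only on $f|_{Z_j}$, and are preserved by the face maps. Take the limit over $j$, and then over $X'$.

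For $m>1$, iterate. Each flow preserves the conditions imposed by the previous ones.
\end{proof}

We write $\Phi_f$ for the time one functor. For commuting functions, uniqueness gives $\Phi_f\Phi_{f'}=\Phi_{f+f'}$. Also $\Phi_c=T_c$ for a constant $c$. For $P\subset B^\circ$ we abbreviate $\cT_{h^{-1}(P)}$ to $\cT_P$. If $f$ is a function on $B$, the action of $\Phi_f$ on $\cT_P$ depends only on $f|_P$.

Recall the linear microlocal cutoff \cite[Sec.~5.2]{KS}, \cite[Part III]{Gu}. Let $P\subset V^*$ be compact and convex, with support function $\ell_P(v)=\max_{b\in P}\langle b,v\rangle$. The inclusion of $\cT_{\{-p\in P\}}(M\times V)$ has a left adjoint $F\mapsto F_P$. It is a convolution along $V\times\R$, with stalks
\begin{equation}\label{eq:cut}
(F_P)_{(x,v,t)}=R\Gamma_c\big(\{(x,v',t'):t'-t>\ell_P(v'-v)\},F\big)[\dim V+1].
\end{equation}
The cone of $F\to F_P$ has no microsupport where $-p$ is interior to $P$.

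\begin{lemma}\label{lem:cut}
For compact convex $P\subset B^\circ$, the inclusion $\cT_P\subset\cT(X\times N)$ has a left adjoint $F\mapsto F_P$. The cone of $F\to F_P$ has no microsupport over the interior of $P$. If $F$ has no microsupport over a neighborhood of $P$, then $F_P=0$.
\end{lemma}

\begin{proof}
Convolution preserves any closed, translation invariant condition on microsupports. For compactly supported kernels this is the estimate for proper pushforward, and every kernel is a colimit of these. So the linear cutoff preserves the condition $p=-f$ of Proposition \ref{prop:stack}. When $f$ is a function of $h$, the flows and the linear cutoff also preserve any closed condition on $h$. We thus obtain a left adjoint, with the stated properties, for the preimage under $f$ of a compact convex set.

Let $Q\supset P$ be a closed ball in the chart. First apply this to a function $f>-1$ with $Q=\{f\le0\}$ and $\operatorname{int}Q=\{f<0\}$, and to the interval $[-1,0]$. Then apply it, inside $\cT_Q$, to a compactly supported extension of $a$ and to the set $P$.
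\end{proof}

By construction, cutoffs commute with external products and with restriction in $N$. They also commute with $\Phi_f$ for $f$ a function on $B$. The functor $H_{\rho,x}$ and its adjoint $H_{\rho^*,x}$ preserve $\cT_P$ by (F4), so \emph{cutoffs commute with Hecke functors}.

\section{Lagrangian sections}\label{sec:sections}

Fix $b_0\in B^\circ$ and a point $y\in X_d$ which is good for $b_0$. In this section and the next, all objects are supported on $X_d$.

A \emph{sheet} is a Legendrian in $\Omega\times\R$ which lifts a holomorphic Lagrangian section of $h$ over a ball around $b_0$. Any two sheets differ by $\phi_f$ for a pluriharmonic function $f$ on the ball. The time one flow of $a_\gamma$ traces the loop $\gamma$ and changes $t$ by $a_\gamma-\int_\gamma\theta=0$. So $f$ is unique up to adding some $a_\gamma$.

We compute microstalks along sheets with transverse test functions $t+\re\varphi$, where $\varphi$ is holomorphic on a chart. We shift by the relative dimension of the chart, so that perverse sheaves have microstalks in degree zero. Along a smooth Legendrian, microstalks are locally constant in continuous families of transverse test functions \cite[Sec.~7.5]{KS}.

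\begin{definition}
An object $F$ is \emph{sectional} if, over a neighborhood of $b_0$, the set $ss(F)$ lies in finitely many sheets with disjoint images in $\Omega$, and its microstalks are finite-dimensional and in degree zero. It is \emph{simple} if there is one sheet and the microstalk has dimension one.
\end{definition}

The flow of a pluriharmonic $f$ moves sheets through sheets, so $\Phi_f$ preserves both properties. A morphism \emph{near $b_0$} is a morphism $F_P\to F_P'$ for some ball $P$ around $b_0$. Its \emph{symbols} are the induced maps on microstalks. If they are all invertible, then the cone has no microsupport near $h^{-1}(b_0)$. By Lemma \ref{lem:cut}, the morphism is then invertible after shrinking $P$.

\begin{lemma}\label{lem:sky}
The skyscraper $k_y=y_!k$ is sectional. Its sheets $S_1,\dots,S_r$ are the branches of $T_y^*X\times\{0\}$, with one-dimensional microstalks.
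\end{lemma}

\begin{proof}
The point $y$ is not closed in $X$, so we must rule out other microsupport in $\Omega$. Let $\xi\in\Omega\setminus T^*_yX$. By (F2), there is a compactly supported function $\chi$ on $\Omega$ which equals $1$ near $\xi$ and vanishes over a neighborhood of $y$. Then $y^!\Phi_{s\chi}\cong y^!$, and by adjunction $\Phi_{s\chi}k_y\cong k_y$ for all $s$. The flow takes $(\xi,0)$ to $(\xi,s)$, while $ss(k_y)\subset\{t=0\}$. Hence $(\xi,0)\notin ss(k_y)$.
\end{proof}

We will construct morphisms by Morse theory on $V$. For a function $f$ on $V^*$, let $\Phi_f$ act on $\cT(V)$ by the flow of $f(-p)$. It takes the skyscraper $k_0$ to an object whose $ss$ is
$$Z_f=\{v=-df(b),\ \ p=-b,\ \ t=f(b)-\langle b,df(b)\rangle\}.$$
Linear test functions $t-\langle b,v\rangle$ are transverse to every $Z_f$, and we use them to compute microstalks on $V$.

\begin{lemma}\label{lem:morse}
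Let $\mathcal S$ be a set of real analytic functions near $b_0$ which is a finite union of cosets of $\Gamma$. Assume that $0\in\mathcal S$, and that no other member has a critical point at $b_0$. Let $\cM\in\cT(V)$. Assume that, for $-p$ near $b_0$, we have $ss(\cM)\subset\bigcup_{f\in\mathcal S}Z_f$, and that the microstalks at points lying on only one $Z_f$ are in degree zero.

Then for some ball $P$ around $b_0$, the symbol map from $H^0\Hom(k_0,\cM_P)$ to the microstalk $E_0$ along $Z_0$ is surjective.
\end{lemma}

\begin{proof}
Let $v_\alpha$ be the distinct points among the $-df(b_0)$. Choose $\eta>0$ such that they are more than $4\eta$ apart. Choose a ball $D$ around $b_0$ on which the hypotheses hold, and over which each $Z_f$ lies within $\eta/2$ of its $v_\alpha$. For small $\delta$ and $|b_1-b_0|<\delta/2$, put
$$\ell(v)=\langle b_1,v\rangle+\delta|v|.$$
For any function $\ell'$ put $\mathsf C(\ell')=R\Gamma_{\{t\ge \ell'\}}(V\times\R,\cM)$. The map $k_{\{t\ge\ell\}}\to k_0$ is a microlocal isomorphism where $|p+b_1|<\delta$. So it becomes invertible after cutting off to the ball $P$ of radius $\delta/4$ around $b_0$. It therefore suffices to show that $H^0\mathsf C(\ell)\to E_0$ is onto.

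We first list the critical points of $t-\ell$. For $f\ne0$, those on $Z_f$ are the solutions of $v=-df(b)$, $b=d\ell(v)$. The Hessians of the $f$ are uniformly bounded, and that of $\ell$ is $O(\delta)$ for $|v|\ge 3\eta$. By the contraction principle there is exactly one solution. It is transverse, and stays so as the Hessian of $\ell$ is scaled to zero. Its coordinate $b$ depends on $b_1$ by a local diffeomorphism. By analyticity and Baire's theorem, we may choose $b_1$ such that each critical point lies on only one $Z_f$. Each then contributes in degree zero.

The only contribution of $Z_0$ is at the vertex $(v,t)=(0,0)$. It is $E_0$, because opening the cone $\{t\geq\ell\}$ to the half-space $\{t\ge\langle b_1,v\rangle\}$ crosses no microsupport near the vertex.

The critical values need not be discrete, so we separate the critical points in space. Let $\chi:V\to[0,1]$ have bounded gradient, equal $1$ on the $\eta$-balls around the $v_\alpha$, and vanish outside the $2\eta$-balls. Choose functions $\chi=\chi_0\le\chi_1\le\cdots$ which increase to $1$, have uniformly bounded gradients, and have compactly supported differences. Fix $\epsilon>0$ so small that the slopes of all $\ell+s\epsilon\chi_j$, for $0\le s\le1$, stay in a compact subset of $D$. For $c\ge0$ consider
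$$\mathsf C(\ell+c+\epsilon)\longrightarrow \mathsf C(\ell+c+\epsilon\chi)\longrightarrow \mathsf C(\ell+c).$$
Passing from $\chi_j$ to $\chi_{j+1}$ is a compactly supported deformation outside the $\eta$-balls, so it is noncharacteristic. Taking the limit over $j$, the first map is an isomorphism. The cone of the second map is a product indexed by $\alpha$. By the microlocal Morse lemma, each factor is a finite extension of the contributions of those critical points near $v_\alpha$ whose values lie in $[c,c+\epsilon)$. So the cone of the composite lies in degree zero, and for $c=0$ it has $E_0$ as a factor.

Finally $\varprojlim_m\mathsf C(\ell+m\epsilon)=0$, since the sets $\{t\ge\ell+m\epsilon\}$ have empty intersection. Thus $\mathsf C(\ell)$ is the limit of the cones of $\mathsf C(\ell+m\epsilon)\to \mathsf C(\ell)$. These form a tower of surjections in degree zero, and the lemma follows.
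\end{proof}

The radius of $P$ depends only on $\eta$, $D$ and the bound on the Hessians.

We say that a sectional object is in \emph{general position} if the differences between its sheets and the $S_i$ are pairwise distinct translations of the torus over $b_0$. A simple object is always in general position.

\begin{proposition}\label{prop:split}
Near $b_0$ we have $k_y\cong\bigoplus_i\cW_i$, with $\cW_i$ simple along $S_i$. Put $\cW=\cW_1$. If $F$ is sectional and in general position, with sheets $\phi_{f_j}(S_1)$ and microstalks $E_j$, then near $b_0$
$$F\cong\bigoplus_jE_j\otimes\Phi_{f_j}\cW.$$
The neighborhood of $b_0$ can be chosen locally uniformly when the sheets vary continuously.
\end{proposition}

\begin{proof}
Fix a small ball $Q$ around $b_0$. For $F\in\cT_Q$, let $\Phi F\in\cT(X\times V)$ be its flow under the functions $a$, and put
$$\cM(F)=(\Phi F)|_{\{y\}\times V}.$$
By (F2) and Lemma \ref{lem:closure}, the restrictions of $\Phi F$ to $\{y\}\times V$ and to $X\times\{0\}$ are noncharacteristic. Both have codimension $n$. We deduce four properties.

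(i) $\Hom(k_0,\cM(F))=\Hom(k_y,F)$.

(ii) $\cM$ commutes with cutoffs, by their construction. It commutes with $\Phi_f$ by Proposition \ref{prop:complete}, since $f(h(\xi))=f(-p)$ on the microsupport of $\Phi F$.

(iii) If $F$ is sectional, then for $-p$ near $b_0$ we have $ss(\cM(F))\subset\bigcup Z_f$. Here $f$ runs over the functions such that some $\phi_f(S_i)$ is a sheet of $F$.

(iv) On $\{\tau=1\}$, the microlocalization of $\cM(F)$ at $(0,0)$ is the direct image under $-a$ of the microlocalization of $F$ at $(y,0)$, compatibly with (i). Indeed, by \cite[Sec.~6.7]{KS} both are direct images of the microlocalization of $\Phi F$ at $(y,0,0)$, which is supported on $p=-a(\xi)$.

By (ii) and (iv), the microstalk of $\cM(F)$ at a point lying only on $Z_f$ is the sum of the microstalks of $\Phi_{-f}F$ along the $S_i$. So it lies in degree zero.

Apply Lemma \ref{lem:morse} to $\cM((k_y)_Q)$. Its hypothesis on critical points holds because the $S_i$ are disjoint. We obtain an endomorphism $e_i$ of $(k_y)_P$ with symbol $1$ on $S_i$ and $0$ on the other sheets. Let $\cW_i$ be the colimit of the iterates of $e_i$. Microstalks commute with colimits of sheaves microsupported on a fixed Legendrian \cite[Sec.~4]{GPS}. So $\cW_i$ is simple along $S_i$, and $(k_y)_P\to\bigoplus\cW_i$ has invertible symbols.

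If $F$ is in general position, Lemma \ref{lem:morse} applies to $\cM(\Phi_{-f_j}F_Q)$. It gives maps $\Phi_{f_j}\cW\to\Phi_{f_j}k_y\to F$ near $b_0$ with arbitrary symbol in $E_j$. Take their sum over bases of the $E_j$. The last assertion follows from the comment after Lemma \ref{lem:morse}.
\end{proof}

\section{The Novikov ring of a fiber}

Let $A(P)=\Hom^\infty(\cW_P,\cW_P)$, and write $\cW_b$ and $A(b)$ when $P=\{b\}$. For $b\in P$ and $\alpha\in H^0\Hom^\infty(F_P,F'_P)$, let $\val_b(\alpha)$ be the supremum of the $c$ such that the cutoff of $\alpha$ to $b$ comes from a map $T_cF_b\to F'_b$. Then $\val_b(\alpha\beta)\ge\val_b(\alpha)+\val_b(\beta)$.

Parallel transport identifies $\Phi_fF$ with $F$ in $\cT^\infty$, and $\Phi_f=T_{f(b)}$ on $\cT_b$. So a map $\Phi_fF_P\to F'_P$ defines an element with $\val_b\ge f(b)$. By Proposition \ref{prop:split}, any two simple objects differ by some $\Phi_f$. Hence $\cW_b$ is independent of all choices up to translation, and the filtered algebra $A(b)$ depends, up to isomorphism, only on $b$ and $d$.

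Fix a basis $\gamma_i$ of $\Gamma$. By Proposition \ref{prop:split} there are isomorphisms $z_i:\Phi_{a_{\gamma_i}}\cW\to\cW$ near $b_0$. For $\gamma=\sum m_i\gamma_i$ put $z^\gamma=z_1^{m_1}\cdots z_n^{m_n}$.

\begin{proposition}\label{prop:series}
Let $P$ be a compact convex set sufficiently close to $b_0$. Then $A(P)$ lies in degree zero. It consists of the series $\sum c_\gamma z^\gamma$ in which, for each $c$, only finitely many terms have $\min_Pa_\gamma\le c$. Cutting off to a smaller set does not change the series, and $\val_b=\min\{a_\gamma(b):c_\gamma\ne0\}$.

The ring $H^0\Hom(\cW_P,\cW_P)$ consists of those series whose terms have $a_\gamma\ge0$ on $P$. If $P$ is a ball, the symbol of such a series is its constant term.
\end{proposition}

\begin{proof}
Shrink $Q$ so that $(k_y)_Q=\bigoplus\cW_i$ and $\cW_i\cong\Phi_{f_i}\cW$, with $f_1=0$. The object $(k_y)_Q$ corepresents $y^!$ on $\cT_Q$, with arbitrary parameters. So the functor $\cM$ splits as $\bigoplus\cM_i$, compatibly with (i) and (ii) above. The composite of the projection $\Phi_{a_\gamma-f_i}k_y\to\Phi_{a_\gamma}\cW$ with $z^\gamma$ gives a map
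$$\Phi_{a_\gamma-f_i}k_0\longrightarrow\cM_i(\cW).$$
Near $b_0$ the Legendrians $Z_{a_\gamma-f_i}$ are disjoint and locally finite. By (iii) and (iv), the sum of these maps over all $i$ and $\gamma$ is a microlocal isomorphism there. It is therefore invertible after cutting off to $P$. In particular
$$\cM_1(\cW_P)\cong\bigoplus_\gamma(\Phi_{a_\gamma}k_0)_P=\bigoplus_\gamma(k_{-\gamma})_P.$$
By \eqref{eq:cut}, the $!$-restriction of this object to $v=0$ is the sheaf $\bigoplus_\gamma k_{[\min_Pa_\gamma,\infty)}$ on $\R$. By (i), $\Hom(T_c\cW_P,\cW_P)$ is its complex of sections supported in $[c,\infty)$, and $A(P)$ is its complex of global sections. The latter is $\varprojlim_c\bigoplus_{\min_Pa_\gamma\le c}k$, as claimed.

For the last assertion, note that after shrinking the ball the nonconstant terms have $\min_Pa_\gamma\ge\epsilon>0$. Their sum then factors through $T_\epsilon\cW$, so it has symbol zero.
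\end{proof}

\begin{lemma}\label{lem:symbol}
The automorphism $z_iz_jz_i^{-1}z_j^{-1}$ of $\cW_P$ has symbol $1$.
\end{lemma}

\begin{proof}
Write $X'=Y/J$, embed $J$ in some $SL_m$, and put $\widetilde X=Y\times^JSL_m$. This is a complex manifold and an $SL_m$-torsor over $X'$. Over an open ball $D$ around $b_0$, the pullback of $\Phi\cW$ to $\widetilde X\times V$ is a rank one microsheaf on a Legendrian $\Sigma$. This Legendrian is an $SL_m$-torsor over $D\times V$, so it is simply connected. It is invariant under $\Gamma$, and $z_i$ identifies the microsheaf with its translate by $\gamma_i$.

The obstructions to a rank one microsheaf on $\Sigma/\Gamma\subset J^1(\widetilde X\times V/\Gamma)$ are the Maslov class and the relative second Stiefel--Whitney class \cite[Part X]{Gu}. The first vanishes because the $z_i$ have degree zero. The second vanishes because $\Sigma/\Gamma$ is parallelizable and $c_1(\widetilde X)$ is even, by (F3). So such a microsheaf exists. Its pullback to $\Sigma$ is isomorphic to a shift of ours, which thus has a $\Gamma$-equivariant structure. Each $z_i$ acts by a scalar multiple of the action of $\gamma_i$, and so these actions commute.
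\end{proof}

\begin{proposition}\label{prop:comm}
The $z_i$ commute. Hence $A(P)$ is a commutative domain, and $A(b)\cong\Lambda_L$.
\end{proposition}

\begin{proof}
For any $b\in B^\circ$ define
$$e(b)=\inf_{\alpha,\beta\in A(b)\setminus0}\big(\val_b(\alpha\beta-\beta\alpha)-\val_b\alpha-\val_b\beta\big)\in[0,\infty].$$
This is independent of choices. For $b$ interior to a ball $P$ as above, we claim that it equals
$$e'=\min_{i,j}\val_b(z_iz_jz_i^{-1}z_j^{-1}-1).$$
Multiplication by $z_i^{\pm1}$ shifts valuations by exactly $\pm a_{\gamma_i}(b)$, so $e(b)\le e'$. Conversely, commuting the generators one at a time gives $\val_b[z^\gamma,z^{\gamma'}]\ge a_{\gamma+\gamma'}(b)+e'$. The inequality $e(b)\ge e'$ follows by linearity and continuity.

By Proposition \ref{prop:series} and Lemma \ref{lem:symbol}, $e'$ is the minimum of a set of nonzero linear functions $a_\gamma$ which are nonnegative on $P$. This minimum is locally finite. So, locally on $B^\circ$, either $e$ is identically infinite, or it is positive and equal to the minimum of finitely many $a_\gamma$.

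Suppose $e(b_0)<\infty$. Then $e$ is finite and continuous on the circle $e^{is}\cdot b_0$, where $\C^*$ acts by scaling the Higgs field. It attains a positive minimum at some $s_0$. Choose $\gamma$ with $e\le a_\gamma$ near this point, with equality at it. Then $a_\gamma(e^{is}\cdot b_0)$ has a positive local minimum at $s_0$. But the holomorphic Liouville form has weight one, so this function has the form $\re(e^{is}w)$ with $w$ constant. It has no positive local minimum. Hence $e(b_0)=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:quant}]
Put $\cW_L=\cW_b$. We have computed its endomorphisms. For every good $y'\in X_d$, Proposition \ref{prop:split} shows that $(k_{y'})_b$ is a sum of $r$ translates of $\cW_L$.

Suppose $F\in\cT_L$ is right orthogonal to all translates of $\cW_L$. Then $y'^!F=0$ for all good $y'$. These restrictions are noncharacteristic, so $F$ vanishes on the open set of good points. Hence $|F|\neq L$. On the other hand $\Phi_fF=T_{f(b)}F$, so $|F|$ is invariant under the Hitchin flows, which are transitive on $L$. Thus $F=0$. This proves (1).

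By \eqref{eq:nilp} we have $SS(F_L)\subset\cN$, so $F_L$ is locally constant on the connected very stable locus of $X_d$. Its costalk at $y$ is $R\Gamma(\R,y^!\cW_L)=\Hom^\infty(k_y,\cW_L)\cong\Lambda_L^r$. This proves (2).
\end{proof}

\section{Harmonic norms}

Let $K$ be a field with a real valuation, and put $|\cdot|=e^{-\val}$.

\begin{definition}\label{def:norm}
A \emph{harmonic norm} on a $K$-local system $\cE$ on $C$ is a family of nonarchimedean norms on its stalks, away from finitely many points, such that:
\begin{enumerate}
\item near every point of $C$, including the omitted ones, the norms are uniformly equivalent;
\item near every point which is not omitted, there is a basis of flat sections $e_j$ which is orthogonal in each stalk, and for which the functions $\log|e_j|$ are harmonic.
\end{enumerate}
The one-forms $d\log|e_j|$ are called the \emph{slopes}.
\end{definition}

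\begin{lemma}\label{lem:norm}
Suppose $\cE$ has a harmonic norm. Then so do its subquotients, and the multiset of slopes is additive in exact sequences. The slopes do not depend on the choice of harmonic norm.
\end{lemma}

\begin{proof}
Let $\cE'\subset\cE$ have rank $m$, and let $w$ be a local flat generator of $\wedge^m\cE'$. On a disk $U$ as in (2), write $w=\sum c_Ie_I$. Then $\log|w|=\max_I\log|c_Ie_I|$ is subharmonic. It is bounded near the omitted points, so it extends subharmonically across them. It is well defined up to local constants, so its Laplacian is an exact positive current on $C$, and hence zero. By the maximum principle, $|w|=|c_Ie_I|$ on all of $U$ for a single $I$.

By Cramer's rule, $\cE'$ then has a basis $e_j+\sum_{i\notin I}c_{ij}e_i$, for $j\in I$, with $|c_{ij}e_i|\le|e_j|$ on $U$. Together with the $e_i$ for $i\notin I$, it forms an orthogonal basis of $\cE$ with the same norms as before. So the induced norms on $\cE'$ and $\cE/\cE'$ are harmonic, with orthogonal bases over the same $U$, and they partition the slopes.

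Now let $|\cdot|_1$ and $|\cdot|_2$ be two harmonic norms. Apply the above to the diagonal in $\cE\oplus\cE$. We find that each norm $\max(|\cdot|_1,e^c|\cdot|_2)$ has an orthogonal basis over a fixed disk $U$, with slopes drawn from a fixed finite set. For $x,x'\in U$, the numbers $\log|e_j|_{x'}-\log|e_j|_x$ record the relative position of the norms at $x$ and $x'$. They are given by a min-max formula, so they vary continuously with $c$. Hence they are constant in $c$, and so are the slopes. For $c\ll0$ we get the first norm, and for $c\gg0$ a multiple of the second.
\end{proof}

\section{The Hecke property}

Choose a good point in every component of $X$, and let $\mathbf W$ be the sum of the resulting simple objects. Put $\mathbf A(P)=\Hom^\infty(\mathbf W_P,\mathbf W_P)$. We continue to write $\cW$ and $A(P)$ for the factors belonging to $X_d$.

\begin{lemma}\label{lem:heckesec}
Let $\rho$ be irreducible. For all but finitely many $x\in C$, the object $H_{\rho,x}\cW$ is sectional and in general position. Its sheets are the $R_{\nu,x}(S_1)$, for $\nu$ a weight of $\rho$. The microstalk is nonzero when $\nu$ is extremal.
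\end{lemma}

\begin{proof}
Omit the branch points of $\widetilde C_{b_0}$. For $\nu\ne\nu'$ the translation $R_{\nu-\nu',x}$ is a nonconstant algebraic function of $\tilde x$. So, after omitting finitely many more points, the sheets $R_{\nu,x}(S_i)$ are pairwise disjoint over $b_0$, and the sheets $R_{\nu,x}(S_1)$ are in general position. By (F4) and (F5), the latter contain the microsupport of $H_{\rho,x}\cW$ near $b_0$. This object is a summand of a cutoff of $H_{\rho,x}k_y$, and the other summands do not meet these sheets. It remains to compute the microstalks of the constructible complex $H_{\rho,x}k_y$.

On a chart, this complex is the pushforward of the twisted product $\mathcal G=k_y\,\widetilde\boxtimes\,\mathrm{IC}_\rho$ along the proper projection $q$ from the Hecke correspondence. Let $\varphi$ be a holomorphic test function transverse to $R_{\nu,x}(S_1)$ at a given point. The microstalk is the cohomology, on a fiber of $q$, of the vanishing cycles of $\mathcal G$ for $\varphi\circ q$.

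A point in the support of these vanishing cycles is a modification of Higgs bundles relating a value of $d\varphi$ to a point of $|k_y|$. By Lemma \ref{lem:sky}, transversality, and the disjointness of the sheets, there is only one such modification near the fiber. Near it $\mathcal G$ is perverse. So the vanishing cycles form a perverse sheaf supported at a point, and the microstalk is finite-dimensional and in degree zero. If $\nu$ is extremal, then $\mathcal G$ is locally a shifted constant sheaf on a manifold, on which $\varphi\circ q$ has an isolated critical point. Its Milnor number is positive.
\end{proof}

\begin{proposition}\label{prop:action}
Let $P$ be a sufficiently small ball around $b_0$, or a point of such a ball. The Hecke functors induce an action of $\QCoh(\Loc)$ on $\Mod(\mathbf A(P))$. It is compatible with shrinking $P$, and the functor
$$\Mod(\mathbf A(P))\to sh_\cN(X),\qquad M\mapsto M\otimes_{\mathbf A(P)}\pi_*\mathbf W_P$$
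is $\QCoh(\Loc)$-linear. A representation $\rho$ acts by a local system of bimodules with stalks $\Hom^\infty(\mathbf W_P,H_{\rho,x}\mathbf W_P)$. These are finitely generated and projective as right modules.
\end{proposition}

\begin{proof}
Let $\mathcal P$ be the category of retracts of finite sums of copies of $\mathbf W_P$, in the idempotent completion of $\cT^\infty(X)$. By Proposition \ref{prop:series}, it is the ordinary category of finitely generated projective $\mathbf A(P)$-modules. By Lemma \ref{lem:heckesec} and Proposition \ref{prop:split}, we can choose $x_0$ and $P$ so that $H_{\rho,x_0}$ preserves $\mathcal P$ for each fundamental representation $\rho$. Taking tensor products and summands, the same holds for every $\rho$.

By (F4), Hecke transforms of objects of $\cT_P$ have bounded momentum along $C^I$. By parallel transport, the Hecke transforms of objects of $\mathcal P$ are therefore constant families over small polydisks in $C^I$, with values in $\mathcal P$. Pullback along a polydisk is fully faithful. So the Hecke action restricts to a compatible system of actions on $\mathcal P$, locally constant over the $C^I$. These extend by colimits to $\Mod(\mathbf A(P))$, and we apply \cite{GKRV}. The compatibilities hold because cutoffs and $\pi_*$ commute with Hecke functors.
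\end{proof}

In particular, $\cO$ acts on the identity functor, which gives a homomorphism $\cO\to A(P)$. If $\rho$ has trivial central character, then $H_\rho$ preserves $X_d$. We write $\cE_\rho$ for the resulting local system of $A(P)$-bimodules.

\begin{proposition}\label{prop:slopes}
Let $\rho$ be irreducible with trivial central character. Let $K$ be a valued field, and let $u:A(b)\to K$ satisfy $\val\circ u\ge\val_b$. Then $\cE_\rho\otimes_{A(b)}K$ has a harmonic norm. Its slopes have the form $\re\langle\nu,\lambda_b\rangle$ with $\nu$ a weight of $\rho$, and every extremal weight occurs.
\end{proposition}

\begin{proof}
Take $b_0=b$, and let $x_0$ be as in Lemma \ref{lem:heckesec}. For $x$ near $x_0$ write $R_{\nu,x}(S_1)=\phi_{f_\nu(x,\cdot)}(S_1)$, with $f_\nu$ smooth. Pull back $dt+\theta$ along both sides as $x$ varies. By (F5) we get
\begin{equation}\label{eq:slope}
d_xf_\nu(x,b)=-\re\langle\nu,\lambda_b\rangle.
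\end{equation}
By Proposition \ref{prop:split}, there is a ball $P$ around $b$ such that, for all $x$ near $x_0$,
$$H_{\rho,x}\cW_P\cong\bigoplus_\nu E_\nu(x)\otimes\Phi_{f_\nu(x,\cdot)}\cW_P.$$
So elements of the stalk $\cE_{\rho,x}$ are series $\sum m_{\mu,\gamma}z^\gamma$ with $m_{\mu,\gamma}\in E_\mu(x)$. The valuation of such a series at $b'\in P$ is the minimum of $f_\mu(x,b')+a_\gamma(b')$ over its nonzero terms.

Transport a nonzero $m\in E_\nu(x_0)$ to $x$, and expand it there. Parallel transport changes valuations by $O(|x-x_0|)$, uniformly in $b'$. Thus
$$\min_{m_{\mu,\gamma}\ne0}\big(f_\mu(x,b')-f_\nu(x,b')+a_\gamma(b')\big)=O(|x-x_0|)\qquad\text{for all }b'\in P.$$
For $(\mu,\gamma)\neq(\nu,0)$, these functions of $b'$ have gradients bounded away from zero, because the sheets are disjoint. Those which occur are at least $-O(|x-x_0|)$ on all of $P$. So, for $x$ close to $x_0$, they exceed a fixed positive constant at the center $b$. The minimum at $b$ is therefore attained by $(\nu,0)$ and by no other term.

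It follows that bases of the spaces $E_\nu(x_0)$ transport to an orthogonal basis over $A(b)$ at $x$, with valuations $f_\nu(x,b)$. We declare their images over $K$ to be orthogonal with the same valuations. Since $u$ does not decrease valuations, bounds on $A(b)$-linear maps persist over $K$. So the norm is well defined, and parallel transport gives condition (1) of Definition \ref{def:norm}. Condition (2) and the description of the slopes follow from \eqref{eq:slope} and Lemma \ref{lem:heckesec}.
\end{proof}

\begin{proposition}\label{prop:inject}
The homomorphisms $\cO\to A(P)\subset A(b)$ are injective.
\end{proposition}

\begin{proof}
Let $P$ be a ball. We first show that only finitely many $b\in\operatorname{int}P$ can induce the same valuation on $\cO$.

Suppose $b_1,\dots,b_N$ do so. Embed the valued domains $A(b_i)$ isometrically in one algebraically closed valued field $K$, in such a way that the maps from $\cO$ agree. Let $\sigma\in\cR(K)$ have this character. Fix an irreducible $\rho$ with trivial central character and regular highest weight.

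An element of $K[\pi_1C]$ acts on the tautological bundle $\rho\otimes\cO(\cR)\otimes K$, and satisfies its characteristic polynomial there. That polynomial has coefficients in $\cO\otimes K$. By Proposition \ref{prop:action}, the action of the element on $\cE_\rho\otimes_{A(b_i)}K$ therefore satisfies its characteristic polynomial on $\rho(\sigma)$. By the density theorem, every irreducible constituent of $\cE_\rho\otimes_{A(b_i)}K$ is then a constituent of $\rho(\sigma)$.

By Lemma \ref{lem:norm}, on a small general disk in $C$, the slopes of all these local systems lie in one set of at most $\dim\rho$ forms. By Proposition \ref{prop:slopes}, this set contains $\re\langle\nu,\lambda_{b_i}\rangle$ for every extremal $\nu$. The extremal weights span $\mathfrak t$, so this tuple of forms determines $b_i$. Hence $N$ is bounded in terms of $\rho$.

Now let $\cO'$ be the image of $\cO$ in $A(P)$. For nonzero $\alpha\in\cO'$, the function $b\mapsto\val_b\alpha$ is continuous and piecewise linear. Choose a convex open $D\subset P$ and elements $\alpha_1,\dots,\alpha_m\in\cO'$ whose valuations are linearly independent linear functions on $D$, with $m$ as large as possible. By maximality, every linear piece on $D$ of every $\val_b\alpha$ lies in their span. So $\val_b|_{\cO'}$ is constant along the fibers of the resulting linear map $D\to\R^m$. By the first step these fibers are finite, and hence $m=n$.

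At a general $b\in D$, distinct monomials in the $\alpha_i$ have distinct valuations. So the $\alpha_i$ are algebraically independent. Since $\cO$ is a finitely generated domain of dimension $n$, we conclude that $\cO\cong\cO'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:hecke}]
Take $P=\{b\}$, and write $A=A(b)=\Lambda_L$. Consider the $\cO(\cR)$-linear category
$$\mathcal D=\Mod(\mathbf A(b))\otimes_{\QCoh(\Loc)}\QCoh(\cR).$$
Let $\widetilde A\in\mathcal D$ be the pullback of the module $A$, and let $\cB$ be its endomorphism algebra. The pushforward of $\widetilde A$ is obtained by applying to $A$ the regular representation of $G^\vee$ at the base point $x$. By adjunction,
$$\cB=\bigoplus_\rho\rho^*\otimes\cE_{\rho,x},$$
where $\rho$ runs over the irreducible representations with trivial central character. So $\cB$ lies in degree zero and is projective as a right $A$-module. The adjoint group of $G^\vee$ acts on it with invariants $A$, and there is a central equivariant map $\cO(\cR)\to\cB$.

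We claim that $\cB$ is commutative. Choose a nonzero $w\in\cO$ such that $\cR$ is a torsor over the locus $w\ne0$. By descent,
$$\cB[w^{-1}]=A[w^{-1}]\otimes_\cO\cO(\cR),$$
which is commutative by Proposition \ref{prop:comm}. By Proposition \ref{prop:inject}, $w$ is a nonzero element of the domain $A$. As $\cB$ is projective over $A$, it embeds in $\cB[w^{-1}]$. This proves the claim.

The commutative $K$-algebra $\cB\otimes_AK$ has countable dimension, and is nonzero because $A$ is a summand of $\cB$. As $K$ is uncountable and algebraically closed, $u$ extends to a homomorphism $\cB\to K$. Let $\sigma_u$ be the resulting point $\cO(\cR)\to K$. Then $K\otimes_\cB\widetilde A$ is an object of
$$\mathcal D\otimes_{\QCoh(\cR)}\Mod(K)=\Mod(\mathbf A(b))\otimes_{\QCoh(\Loc)}\Mod(K).$$
Its component over $A$ is $K\otimes_\cB\cB=K$, with $A$ acting through $u$. The functor of Proposition \ref{prop:action} carries it to a Hecke eigensheaf with eigenvalue $\sigma_u$, whose restriction to $X_d$ is $F_L\otimes_AK$. This proves (1), and (2) is Proposition \ref{prop:inject}.

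Since $\cB$ is commutative, the two actions of $A$ on $\cE_\rho$ agree. The eigenproperty then gives $\rho(\sigma_u)\cong\cE_\rho\otimes_AK$, and Proposition \ref{prop:slopes} provides the harmonic norm in (3). By Lemma \ref{lem:norm}, its slopes depend only on the character of $\sigma_u$.

Evaluate the slopes on a general tangent vector $\partial$ to $C$. If $\rho$ has highest weight $\nu$, the largest value is the pairing of $\nu$ with the dominant conjugate of $\re\lambda_b(\partial)$. As $\nu$ varies, these values determine the Weyl orbit of $\re\lambda_b(\partial)$. As $\partial$ varies, they determine $b$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:general}]
The ring $\cO$ is countable, and the domain $\Lambda_L\supset\cO$ has the cardinality of the continuum. So any embedding $\cO\to\C$ extends to some $u:\Lambda_L\to\C$. Then $\sigma$ and $\sigma_u$ have the same character. It lies in the locus over which $\cR$ is a torsor, so they are isomorphic.
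\end{proof}

\section{Discussion}

We close with some comments on the scope of these results.

\emph{Comparison with the Langlands correspondence.} Suppose the character of $\sigma_u$ is injective. By \cite{GLC}, every eigensheaf with this eigenvalue is the tensor product of a standard one with a complex of vector spaces. By the first paper of that series, the characteristic cycle of the standard one is the nilpotent cone, so its generic rank is $r$. Theorem \ref{thm:quant} then identifies our sheaf with the standard one, up to shift. Thus the very general Betti Hecke eigensheaf is a specialization of the quantization of any given smooth Hitchin fiber.

\emph{Other groups.} We took $G$ adjoint so that $\Omega$ is a manifold. For any semisimple $G'$ with adjoint group $G$, pullback along $\mathrm{Bun}_{G'}(C)\to X$ commutes with Hecke functors. So our sheaves give eigensheaves for $G'$ as well, on which the center of $G'$ acts trivially.

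\emph{Coordinates.} The filtered ring $A(b)$ is intrinsic, but its identification with $\Lambda_L$ depends on the $z_i$. These are unique up to scalars and higher order terms. We expect the resulting changes of coordinates to be the wall-crossing transformations of the mirror, and the maps $\cO\to A(P)$ to be its affinoid charts. We have proved that these maps are dominant and separate the points of $P$, but not that they are open embeddings.

\emph{What remains.} We have not treated singular Hitchin fibers, where the action coordinates are not available. Nor have we compared our sheaves with the microsheaves of \cite{Sh}. That would require a version of the comparison in \cite{KPS} which is compatible with passing from $T^*X$ to its stable locus.

\end{document}
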